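\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\renewcommand{\phi}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\NS}{\mathsf N}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Tr}{Tr}
\numberwithin{equation}{section}

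\begin{document}

\title[Formal deformations of varieties of general type]{Formal deformations of varieties of general type: the mixed characteristic case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a proper smooth formal scheme over a complete discrete valuation ring of mixed characteristic is algebraizable if its special fiber is projective and of general type, and that its two fibers then have the same canonical volume. No ample line bundle is assumed to lift, and there is no restriction on the dimension or on the residue characteristic. The proof uses an almost vanishing theorem for twists of the integral structure sheaf, together with Scholze's computation of pro-\'etale cohomology. A second ingredient is a Morse inequality for divisor classes which exist only on the special fiber.
\end{abstract}

\maketitle
\tableofcontents

\section*{Notation}

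\begin{itemize}
\item Let $k$ be a complete discretely valued field of characteristic $0$, with uniformizer $\pi$ and residue field $\kappa$ of characteristic $p>0$.

\item Let $C$ be the completed algebraic closure of $k$, normalized by $\log|\pi|=-1$. For $c\in\QQ$, the symbol $\pi^c$ stands for any element of $C$ with $\log|\pi^c|=-c$. The word \emph{almost} refers to the maximal ideal of $\cO_C$.

\item Line bundles are often written additively. The volume of a line bundle $G$ on a proper space of dimension $n$ is $\vol(G)=\limsup n!\,h^0(rG)/r^n$. For a linear system $\Lambda$ on an $n$-dimensional variety, $[\Lambda]$ is the top self-intersection of its moving part, computed after blowing up the base ideal.

\item For a tuple or an ideal $s$ of functions, $|s|$ is the maximum of the absolute values of its members. Numerical parameters are taken to be rational.
\end{itemize}

\section{Introduction}

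Let $\cX$ be a proper smooth formal scheme over $\cO_k$, with generic fiber $X$. Assume that its special fiber $X_0$ is projective and geometrically connected, of dimension $n\geq1$.

If an ample line bundle lifts from $X_0$ to $\cX$, then $\cX$ is algebraizable by Grothendieck's existence theorem. In general there are obstructions in $H^2(X_0,\cO)$, and $X$ can be far from algebraic, as happens for liftings of K3 surfaces and of abelian varieties. The canonical bundle, on the other hand, always lifts. One is thus led to ask whether $\cX$ must be algebraizable when $X_0$ is of general type, that is, when $\vol(K_{X_0})>0$. This is easy if $K_{X_0}$ is nef: then $h^1(X_0,mK_{X_0})=O(m^{n-1})$, so most pluricanonical forms lift. Otherwise the obstruction space can have the same order of growth as the space of sections.

Over the complex numbers the problem is well understood. Siu \cite{Siu} proved the invariance of plurigenera for smooth projective families of general type. Koll\'ar \cite{Kol} removed the projectivity of the family by extending the minimal model program from the central fiber. For K\"ahler families, see Hacon--Li--Rao \cite{HLR} and Li--P\u aun--Wang--Zhou \cite{LPWZ}. In mixed characteristic the individual plurigenera can jump \cite{Suh}, and Kodaira vanishing fails. The invariance of the Kodaira dimension is known for surfaces \cite{KU}, and there are results on deformations of threefolds for $p>5$, conditional on resolution of singularities \cite{BBF}. To our knowledge the question above was open in general. We answer it affirmatively.

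\begin{thm}[see Theorem \ref{thm.main} and Corollary \ref{cor.alg}]\label{intro.main}
Suppose that $X_0$ is of general type. Then $\vol(K_X)=\vol(K_{X_0})$, and $\cX$ is the completion of a proper smooth algebraic space over $\cO_k$.
\end{thm}

Let us describe the proof. Write $K$ for the canonical class and fix an ample bundle $A$ on $X_0$. Siu's method extends sections of $mK+A$ by induction on $m$. Here a multiple of $A$ lifts modulo any given power of $\pi$, but no fixed multiple need lift to all orders, and the errors made in such an induction accumulate. We therefore perform only one extension step, and replace the induction by a variational argument.

The extension step comes from $p$-adic Hodge theory. A model function $\phi$ on $X$, that is, a vertical $\QQ$-divisor on a blow-up of $\cX$, defines an invertible $\cO^+$-module $\cO^+(\phi)$ on $X_{C,\mathrm{\acute et}}$ and a curvature class $dd^c\phi$ on the special fiber of the blow-up.

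\begin{thm}[see Theorem \ref{thm.van}]
Let $L$ be a line bundle on $\cX/\pi^N$, and let $0\leq\phi_1-\phi_2\leq N$. Suppose that for some $\delta>0$ both classes $L-\delta A+dd^c\phi_i$ are nef on $\{\phi_1>\phi_2\}$. Then
\[
H^i\bigl(X_C,\ L\otimes\cO^+(\phi_1)/\cO^+(\phi_2)\bigr)
\]
is almost zero for $i>n$.
\end{thm}

Scholze's description of the cohomology of $\hO$ turns classes of degree $n$ into $n$-forms. In this way sections of $K+L$ lift from $X_0$ to any prescribed finite order.

For the variational argument, we consider metrics on $M=K+sA$ which are semipositive down to a large depth. Their masses at the generic point of $X_0$ define a volume $V(M)$, and nearly extremal metrics define a curve class $\gamma$. Counting sections on vertical divisors gives
\[
\gamma(M)=V(M)
\]
(Theorem \ref{thm.orth}). The count is possible because $A$ is numerically a vertical divisor on each member of a finite cover of $X$. The extension step gives
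\[
\gamma(K)\geq \vol(K_{X_0})^{1/n}\,V(M)^{1-1/n}
\]
(Proposition \ref{prop.key}), because its errors are confined to a set of small mass. As $\gamma(M)\geq\gamma(K)$ for $s\geq0$, we get $V(K+sA)\geq\vol(K_{X_0})$. This uniform bound allows $s$ to decrease past $0$. At that point the line bundle under consideration exists on $\cX$, and its sections lift to all orders.

Several ideas are borrowed. The use of Frobenius to pass from an approximate statement to an almost exact one goes back to Faltings and Scholze \cite{Sch2}, and Theorem \ref{thm.van} is modeled on Bhatt's vanishing theorem \cite{Bha}. The functions $\tau(\phi)$ of \S\ref{ss.trace} play the role of the test ideals of \cite{BMP,HLS}. The identity $\gamma(M)=V(M)$ is an analogue of the orthogonality and differentiability theorems of \cite{BDPP,BFJ1}. Model functions and their energy are used as in \cite{BFJ2}, and the count in the appendix follows \cite{Yua,BGJKM}. The additional difficulty here is that the polarization does not exist on the generic fiber.

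\section{Model functions and truncated metrics}

The equality of volumes is unaffected by extending $k$, so we assume that $\kappa$ is algebraically closed. Fix a very ample $A$ on $X_0$ such that $A\pm K$ are ample, and sections $\lambda_0,\dots,\lambda_n$ of $A$ without common zero. Put $\NS=\QQ K+\QQ A\subset N^1(X_0)_\QQ$. Raising lifts of transition functions to the power $p^N$ shows that $p^NA$ lifts to $\cX/\pi^N$.

We shall use the following facts on projective varieties of dimension $n$, which hold in every characteristic \cite{Laz,Tak}. If $P,P'$ are nef and $G$ is big, then
\begin{equation}\label{eq.KT}
G\cdot P^{n-1}\geq\vol(G)^{1/n}(P^n)^{1-1/n},\qquad \vol(P-P')\geq P^n-nP^{n-1}P'.
\end{equation}
The function $(P^n)^{1/n}$ is superadditive on nef classes. Finally, $[H^0(rG)]/r^n$ is arbitrarily close to $\vol(G)$ for suitable, sufficiently divisible $r$ (Fujita approximation).

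\subsection{Models and intersection numbers}\label{ss.models}
A \emph{model} is the normalization $\cW$ of an admissible blow-up of $\cX\otimes\cO_{k'}$, with $k'/k$ finite. Its special fiber $\cW_0$ is projective. A vertical $\QQ$-Cartier divisor $D$ on $\cW$ defines a function $\phi=\frac1m\log|a|$ on the Berkovich space of $X_C$, where $a$ is a local generator of $\cO(mD)$. We call $\phi$ a \emph{model function} and write $D=D_\phi$. Model functions form a $\QQ$-vector space which is stable under $\max$ and contains $\log|\fa|$ for every open coherent fractional ideal $\fa$. One has $\phi\geq0$ if and only if $D_\phi$ is effective.

In each argument we choose a model on which the finitely many functions at hand, and the maxima formed from them, are defined. Let $dd^c\phi\in N^1(\cW_0)_\QQ$ be the class of $\cO(D_\phi)$, and put $M_\phi=M+dd^c\phi$. We call $\phi$ \emph{$M$-psh} if $M_\phi$ is nef, and \emph{relatively nef} if $dd^c\phi$ is nef over $X_0$. An irreducible subvariety of $\cW_0$ \emph{lies in} $\{f>0\}$ if it is contained in the support of $D_{\max(f,0)}$, or equivalently if $f>0$ at the points specializing to its generic point. A class is \emph{nef on} $\{f>0\}$ if it has nonnegative degree on the curves lying there. These notions do not depend on the model.

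The generic point of $X_0$ gives the \emph{Gauss point} $g$. We write $T|_g$ for the restriction of a class $T$ to the normalized strict transform of $X_0$. Each model carries a relatively ample function $\rho\leq0$ with $\rho(g)=0$, coming from the ideal blown up. If $\phi$ is relatively nef, then $\phi+\ep\rho$ is relatively ample, so it has the form $\frac1m\log|\fa|$ for a fractional ideal $\fa$ on $\cX\otimes\cO_{k'}$. It follows that $\phi\leq\phi(g)$, and that $\phi$ is a uniform limit of functions $p^{-e}\log|\fa|$.

For classes $T_1,\dots,T_n$ on $\cW_0$, we regard $T_1\cdots T_n$ as the measure on the set of components $E$ of $\cW_0$ given by
\[
T_1\cdots T_n(E)=b_E\,(T_1\cdots T_n\cdot E),\qquad b_E=\ord_E(\pi)/[k':k].
\]
Note that $b_g=1$. By the projection formula, the mass at $g$ and the integrals of model functions are independent of the model.

\begin{lemma}\label{lem.stokes}
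One has $\int f\,dd^cf'\,T_2\cdots T_n=\int f'\,dd^cf\,T_2\cdots T_n$ for all model functions $f,f'$.
\end{lemma}

\begin{proof}
We may assume that $D=D_f$ and $D'=D_{f'}$ are effective and Cartier. In the Grothendieck group of coherent sheaves supported on $\cW_0$, the class of $\cO_D\otimes^L\cO_{D'}$ equals both $(1-\cO(-D'))[\cO_D]$ and $(1-\cO(-D))[\cO_{D'}]$. By d\'evissage this is the Grothendieck group of $\cW_0$. Now intersect with $T_2\cdots T_n$.
\end{proof}

In particular, adding classes $dd^c\phi$ does not change total masses. Call $f$ \emph{$c$-bounded} if it is a difference of two $cA$-psh functions. The total variation of a product of classes $M_f$, with the $f$ $c$-bounded, is bounded in terms of $c$ and the classes $M$. Hence, if $\phi,\phi'$ and $y\chi$ are $c$-bounded, Lemma \ref{lem.stokes} gives
\begin{equation}\label{eq.cutoff}
\Bigl|\int\chi\,(M_\phi^i-M_{\phi'}^i)H^{n-i}\Bigr|\leq B\,\frac{\sup|\phi-\phi'|}{y},
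\end{equation}
where $B$ depends only on $c$ and on $M,H\in\NS$.

\begin{lemma}\label{lem.max}
Let $w=\max(u,v)$ and let $Z\subset\cW_0$ be an irreducible subvariety. If $Z$ lies in $\{u>v\}$, then $dd^cw|_Z=dd^cu|_Z$. Otherwise $(dd^cw-dd^cv)|_Z$ is effective.
\end{lemma}

\begin{proof}
The effective divisors $D_{w-u}$ and $D_{w-v}$ have disjoint supports, since $\min(w-u,w-v)=0$.
\end{proof}

Thus $M$-psh functions are stable under $\max$. Sums, maxima and minima of two $c$-bounded functions are $2c$-bounded.

\begin{lemma}\label{lem.sections}
Let $v$ be a model function and $L$ a line bundle on $\cW/\pi$, trivialized on a finite affine cover $(U_a)$. Let $g_{ab}$ be lifts of its transition functions. Let $s_a$ be tuples of analytic functions on $U_{a,C}$, and put $u_a=\max(\log|s_a|,v)$. Suppose that for some $\eta>0$ and all $a,b$,
\[
\log|s_a-g_{ab}s_b|\leq\max(v,u_a-\eta).
\]
Then the $u_a$ glue to a model function $u$. On the reduced support of $D_{u-v}$, the class $L_u$ is that of a line bundle generated by sections induced by the $s_a$. In particular $L_u$ is nef on $\{u>v\}$.
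\end{lemma}

\begin{proof}
As $v$ is bounded below, we may approximate the $s_a$ by functions defined over a finite extension of $k$. The hypothesis gives $u_a=u_b$ on overlaps. So, for $m$ sufficiently divisible, the integral closures of the fractional ideals $(s_a)^m+\cO(mD_v)$ glue, and they define $mu$. By the proof of Lemma \ref{lem.max}, the tuple $s_a$ generates $\cO(D_u)$ near the support of $D_{u-v}$. On that support $s_a-g_{ab}s_b$ vanishes as a section of $\cO(D_u)$.
\end{proof}

\subsection{Truncated metrics and their volumes}

\begin{defn}
For $M\in\NS$ and $d>0$, let $\cP_d(M)$ be the set of model functions $\phi\geq-d$ such that $\phi(g)=0$ and $M_\phi$ is nef on $\{\phi>-d\}$. Put
\[
V_d(M)=\sup_{\phi\in\cP_d(M)}M_\phi^n(g),\qquad V(M)=\inf_dV_d(M),
\]
with $V_d(M)=0$ if $\cP_d(M)$ is empty. Let $\cC$ be the set of $M$ for which every $\cP_d(M)$ is nonempty. Let $\cC^\circ$ be the set of $M$ such that $M-\delta A\in\cC$ for some $\delta>0$.
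\end{defn}

\begin{lemma}\label{lem.basic}
\begin{enumerate}
\item If $c\geq0$ and $\Theta=M+cA$ is nef, then every $\phi\in\cP_d(M)$ is $\Theta$-psh, and $\phi\leq0$.
\item The set $\cP_d(M)$ is stable under $\max$, and $M_\phi^n(g)$ increases with $\phi$. For $H$ nef, $\cP_d(M)\subset\cP_d(M+H)$. The number $V_d(M)$ decreases with $d$.
\item The set $\cC$ is a convex cone containing the nef classes. The set $\cC^\circ$ is open, and $V^{1/n}$ is positive, homogeneous, concave and continuous on it.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (2) follow from Lemma \ref{lem.max}, applied to $\max(\phi,-d')$ for $d'\leq d$ and to $\max(\phi,\phi')$. For (3), let $\phi\in\cP_d(M)$ and $\phi'\in\cP_d(M')$. Then $\max(\phi+\phi',-d)\in\cP_d(M+M')$, and its class at $g$ is $(M_\phi+M'_{\phi'})|_g$. Also $t\phi\in\cP_{td}(tM)$ for $t>0$. So $V^{1/n}$ is superadditive and homogeneous on $\cC$, and $V(\delta A)\geq\delta^nA^n$. A nonnegative concave function is locally Lipschitz in the interior of its domain.
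\end{proof}

Linear systems on $X_0$ provide truncated metrics of very small depth.

\begin{lemma}\label{lem.germ}
Let $\Phi$ be relatively nef with $\Phi(g)=0$, and suppose that $M_\Phi|_g$ is big. For every $\ep>0$ there are $\sigma\in(0,1]$ and $\zeta\in\cP_\sigma(M)$ with
\[
\zeta\leq\max(\Phi,-\sigma),\qquad M_\zeta^n(g)\geq\vol(M_\Phi|_g)-\ep.
\]
\end{lemma}

\begin{proof}
After adding a small multiple of $\rho$, we may assume that $\Phi=\frac1m\log|\fa|$. For suitable $r$, the space $\Lambda=H^0(rmM_\Phi|_g)$ satisfies $[\Lambda]\geq(rm)^n(\vol(M_\Phi|_g)-\ep)$. It consists of sections of $rmM$ on $X_0$ which are integral over $\fa^r\cO_{X_0}$. Lift a basis of $\Lambda$ locally to a tuple $s$, and lift the equations of integral dependence. This gives $\log|s|\leq\max(r\log|\fa|,-\sigma')$ for some $\sigma'\in(0,1]$. By Lemma \ref{lem.sections}, we can take $\sigma=\sigma'/rm$ and $\zeta=\max(\frac1{rm}\log|s|,-\sigma)$.
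\end{proof}

\section{An extension theorem on the pro-\'etale site}

\subsection{Twisted structure sheaves and their acyclicity}
For a model function $\phi$ with $mD_\phi$ Cartier, let $\cO^+(\phi)$ be the sheaf on $X_{C,\mathrm{\acute et}}$ of functions $f$ such that $f^m\in\cO(mD_\phi)\cO^+$. It is an invertible $\cO^+$-module, because invertible functions have $m$-th roots \'etale locally. Let $\hO^+(\phi)$ be its completion on the pro-\'etale site. For $\phi_1\geq\phi_2$, put
\[
\cT(\phi_1,\phi_2)=\cO^+(\phi_1)/\cO^+(\phi_2).
\]
Its \'etale and pro-\'etale cohomology agree \cite[Corollary 3.17]{Sch2}. If $\phi_1-\phi_2\leq N$, it can be twisted by any line bundle on $\cX/\pi^N$.

We need the following theorem of Zavyalov \cite[\S1.2]{Zav}. \emph{Let $\mathfrak Y$ be an admissible formal $\cO_C$-scheme whose generic fiber has dimension $n$, and let $\nu$ be the specialization map from the \'etale site of the generic fiber. Then the sheaves $R^b\nu_*(\cO^+/p)$ on $\mathfrak Y/p$ are quasi-coherent and almost coherent, and they are almost zero for $b>n$.}

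\begin{lemma}\label{lem.acoh}
Suppose that $0\leq\phi_1-\phi_2\leq1$, and that the $mD_{\phi_i}$ are Cartier on $\cW$ for some $m$ prime to $p$. Then the sheaves $R^b\nu_*\cT(\phi_1,\phi_2)$ on $\cW_{\cO_C}/p$ have the same three properties.
\end{lemma}

\begin{proof}
Locally on $\cW$, and after adding a constant to $\phi_i$, the sheaf $\cO(mD_{\phi_i})$ is generated by a regular function $a$. The finite cover obtained by adjoining $a^{1/m}$ is a $\mu_m$-torsor on the generic fiber, and it trivializes $\cO^+(\phi_i)$. Applying Zavyalov's theorem to this cover and taking $\mu_m$-invariants, we get the assertion for $\cO^+(\phi_i)/p$. Now use the periodic resolution
\[
\cdots\longrightarrow\cO^+(\phi_1)/p\xrightarrow{\ p\ }\cO^+(\phi_2)/p\longrightarrow\cO^+(\phi_1)/p\longrightarrow\cT(\phi_1,\phi_2)\longrightarrow0.
\]
The resulting spectral sequence converges, since $\nu_*$ has finite cohomological dimension on torsion sheaves \cite[\S2.8]{Hub}.
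\end{proof}

\begin{thm}\label{thm.van}
Let $0\leq\phi_1-\phi_2\leq N$, put $\cT=\cT(\phi_1,\phi_2)$, and let $L$ be a line bundle on $\cX/\pi^N$.
\begin{enumerate}
\item If both classes $L-\delta A+dd^c\phi_i$ are nef on $\{\phi_1>\phi_2\}$ for some $\delta>0$, then $H^b(X_C,\cT\otimes L)$ is almost zero for $b>n$.
\item Suppose that $N=1$ and that one can take $\delta=n+1$. For each $\ep>0$ there are finitely many classes in $H^n(X_C,\cT\otimes L)$ which, on every affine open $U\subset\cX$, generate a module containing $\pi^\ep H^n(U_C,\cT\otimes L)$.
\item If $\phi$ is relatively nef and $U\subset\cX$ is affine, then $H^{n+1}(U_C,\hO^+(\phi))$ is almost zero.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Filtering $\cT$ by convex combinations of $\phi_1$ and $\phi_2$, we may assume that $N=1$. Let $Z$ be the support of $D_{\phi_1-\phi_2}$. Put $\phi_i'=\lambda(\phi_i+\ep'\rho)$, with $\ep'$ small and then $\lambda<1$ close to $1$. We can arrange that the classes $L+dd^c\phi_i'$ are ample on $Z$, that the denominators of the $D_{\phi_i'}$ are prime to $p$, and that $|\phi_i'-\phi_i|\leq\ep$ for a given $\ep>0$. Multiplication by $\pi^{2\ep}$ on $\cT$ factors through $\cT(\phi_1',\phi_2')$. So it suffices to treat the case where, for some $m$ prime to $p$, the $\cL_i=mL+mD_{\phi_i}$ are line bundles which are ample on $Z$.

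Put $f=\phi_1-\phi_2$, and let $q$ be a power of $p$. The sheaf $\cT\otimes L$ has a filtration with the $q$ graded pieces
\[
\cT_i=\cT\bigl(\phi_1-\tfrac iqf,\ \phi_1-\tfrac{i+1}qf\bigr)\otimes L,\qquad 0\leq i<q.
\]
We have $p\in\cO^+(-f)$, and Frobenius is surjective on the sheaf $\cO^+/p$. Hence $x\mapsto x^q$ is a semilinear isomorphism from $\cT_i$ onto
\[
\cT_i'=\cT\bigl(q\phi_1-if,\ q\phi_1-(i+1)f\bigr)\otimes L^{\otimes q}.
\]
Note that $q\phi_1-if=(q-i)\phi_1+i\phi_2$. Dividing $q-i$ and $i$ by $m$, we can write $\cT_i'=\cT''\otimes\cL_1^{\otimes a_1}\otimes\cL_2^{\otimes a_2}$. Here $a_1+a_2\geq q/m-2$, and $\cT''$ belongs to a finite list independent of $q$.

By Lemma \ref{lem.acoh}, $R^b\nu_*\cT''$ is almost zero for $b>n$, and for every $b$ it is an almost coherent sheaf on a projective $\cO_C/\pi$-scheme supported on $Z$. Given $\ep>0$, it therefore receives a map from a finitely presented sheaf, with kernel and cokernel killed by $\pi^\ep$. That sheaf descends to a finite extension of $k$, where Serre vanishing applies. By the Leray spectral sequence, for every $\ep>0$ and all large $q$, the groups $H^b(X_C,\cT_i')$ with $b>n$ are killed by $\pi^\ep$. By semilinearity $H^b(X_C,\cT_i)$ is killed by $\pi^{\ep/q}$. So $H^b(X_C,\cT\otimes L)$ is killed by $\pi^\ep$, which proves (1).

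(2) We make the same perturbation, using $L-nA$ in place of $L$. Then the conclusion of (1) holds for $L+jA$ for all $j\geq-n$. The Koszul complex of $\lambda_0,\dots,\lambda_n$ shows that
\[
H^n(X_C,\cT\otimes(L+jA))^{\oplus(n+1)}\longrightarrow H^n(X_C,\cT\otimes(L+(j+1)A))
\]
is almost surjective for $j\geq0$. By Lemma \ref{lem.acoh} and proper pushforward, the higher direct images of $\cT$ on $\cX_{\cO_C}/\pi$ are quasi-coherent and almost coherent. So every class over $\{\lambda_i\neq0\}$ extends to $X_C$ after multiplication by a power of $\lambda_i$. It follows that $H^n(X_C,\cT\otimes L)$ almost generates the $n$-th direct image of $\cT\otimes L$. This sheaf is almost of finite type, which gives (2).

(3) Over $U$, the proof of (1) applies to $\cT(\phi,\phi-1)$, with relative Serre vanishing. Hence $H^{n+1}(U_C,\cO^+(\phi)/\pi^r)$ is almost zero for all $r$, and the transition maps on $H^n$ are almost surjective. Now pass to the limit, using that $\hO^+(\phi)$ is almost the derived limit of its reductions \cite[Lemmas 3.18, 4.10]{Sch2}.
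\end{proof}

\subsection{From pro-\'etale cohomology to differential forms}\label{ss.trace}
Call an affine open $U\subset\cX$ \emph{small} if it is \'etale over a formal torus, with coordinates $T_1,\dots,T_n$. Write $U_{\cO_C}=\Spf R$. The perfectoid cover obtained by extracting $p$-power roots of the $T_i$ has group $\Gamma\simeq\ZZ_p^n$ and ring
\[
R_\infty=\widehat{\bigoplus}_{\alpha\in(\ZZ[1/p]\cap[0,1))^n}R\cdot T^\alpha .
\]
Trivialize $\ZZ_p(1)$. Scholze's isomorphism $R^n\nu'_*\hO\simeq\Omega^n$, where $\nu'$ is the projection from the pro-\'etale to the \'etale site, gives an $R$-linear map
\[
\Tr\colon H^n(U_C,\hO)\longrightarrow\Omega^n(U_C)
\]
compatible with restriction. The map $H^n(\Gamma,R_\infty)=(R_\infty)_\Gamma\to H^n(U_C,\hO^+)$ is an almost isomorphism, and $\Tr$ sends the class of $\sum a_\alpha T^\alpha$ to $\pm a_0\bigwedge_i d\log T_i$. For these facts see \cite[Proposition 3.23, Lemma 3.24]{Sch3} and \cite[Lemmas 4.10, 5.5]{Sch2}.

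We measure $n$-forms by means of a local generator of $K$ on $\cX$. For a model function $\phi$ and a point $x$, set
\[
\tau(\phi)(x)=\sup\ \log|\Tr(\xi)(x)|.
\]
Here $U$ runs through the small opens with $x\in U_C$, and $\xi$ through $H^n(U_C,\hO^+(\phi))$. The operation $\tau$ is monotone and commutes with adding constants, and $\tau(0)\leq0$.

\begin{lemma}\label{lem.tau}
If $\phi$ is relatively nef, then $\tau(\phi)\geq\phi$.
\end{lemma}

\begin{proof}
We may assume that $\phi=p^{-e}\log|\fa|$ for an open ideal $\fa$. Given $x\in U_C$, choose $a\in\fa(U)$ with $|a(x)|=|\fa(x)|$. By the approximation lemma \cite[Corollary 6.7]{Sch1}, for any $c$ there is $a'\in R_\infty[1/p]$ which has $p$-power roots and satisfies $|a-a'|\leq|p|^{1/2}\max(|a|,|p|^c)$ everywhere. For large $c$, the root $b=(a')^{1/p^e}$ is a section of $\hO^+(\phi)$, and $\log|b|=\phi(x)$ at the points above $x$. Write $b=\sum a_\alpha T^\alpha$. Some $a_\alpha$ satisfies $\log|a_\alpha(x)|\geq\phi(x)$. The element $bT^{-\alpha}$ defines a class in $H^n(U_C,\hO^+(\phi))$ whose trace is $\pm a_\alpha\bigwedge_i d\log T_i$.
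\end{proof}

In what follows, $(U_a)$ is a finite cover of $\cX$ by small opens on which the line bundles at hand are trivial, and $g_{ab}$ denotes lifts of transition functions.

\begin{lemma}\label{lem.traces}
Let $\phi_1,\phi_2$ be relatively nef with $0\leq\phi_1-\phi_2\leq N$. Let $L$ be a line bundle on $\cX/\pi^N$, let $\xi$ be a finite family in $H^n(X_C,\cT(\phi_1,\phi_2)\otimes L)$, and let $\ep>0$. Then $\pi^\ep\xi$ lifts to each $H^n(U_{a,C},\hO^+(\phi_1))$, and the traces $s_a$ of the lifts satisfy
\[
\log|s_a|\leq\tau(\phi_1),\qquad\log|s_a-g_{ab}s_b|\leq\tau(\phi_2).
\]
If $\xi$ is as in Theorem \ref{thm.van} \emph{(2)}, then also $\tau(\phi_1)-2\ep\leq\max(\log|s_a|,\tau(\phi_2))$.
\end{lemma}

\begin{proof}
For small $U$, use the exact sequence
\[
H^n(U_C,\hO^+(\phi_2))\to H^n(U_C,\hO^+(\phi_1))\to H^n(U_C,\cT(\phi_1,\phi_2))\to H^{n+1}(U_C,\hO^+(\phi_2)).
\]
Its last term is almost zero by Theorem \ref{thm.van} (3).
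\end{proof}

\subsection{Lifting from the special fiber}
Let $I\geq N\geq1$ be integers, and let $L$ be a line bundle on $\cX/\pi^N$ with class in $\NS$. Let $\Phi,\psi$ be model functions with $-Y\leq\psi\leq0$, and put $\Phi_i=\Phi-(i/Y)\psi$. We assume that there is $\delta'>0$ such that, for all rational $i\in[0,I+1]$,
\begin{equation}\label{eq.hyp}
\Phi_i\leq0,\quad \Phi_i\text{ is relatively nef},\quad L-\delta'A+dd^c\Phi_i\text{ is nef on }\{\psi>-Y\}.
\end{equation}

\begin{prop}\label{prop.lift}
Let $0<\sigma\leq1$, and let $\zeta\in\cP_\sigma(L-(n+2)A)$ satisfy $\zeta\leq\max(\Phi,-\sigma)$. Let $\theta\in(0,1]$ be so small that $A-2\theta L$ is nef, and put $\eta=\theta\sigma/2$.
\begin{enumerate}
\item For every $\ep>0$ there are tuples $s_a$ of $n$-forms on $U_{a,C}$ with $\log|s_a|\leq0$ and
\[
\log|s_a-g_{ab}s_b|\leq\tau(\Phi_N)-N,\qquad\max(\log|s_a|,-\eta)\geq(1+\theta)\zeta-\ep.
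\]
\item There are model functions $t,u\leq0$ such that
\begin{enumerate}
\item $t\geq\Phi-1$, and $K+L+(n+1)A+dd^ct$ is nef on $\{t>-I/2\}$;
\item $u\geq t-N/3$, and $K+L+dd^cu$ is nef on $\{u>t-N/3\}$;
\item $u(g)=0$, and $(dd^cu-(1+2\theta)dd^c\zeta)|_g$ is effective.
\end{enumerate}
\end{enumerate}
\end{prop}

\begin{proof}
By the choice of $\theta$, the class $L-(n+1)A+(1+\theta')dd^c\zeta$ is nef on $\{\zeta>-\sigma\}$ for $0\leq\theta'\leq2\theta$.

(1) Put $\zeta^\flat=\max(\zeta,-\sigma/2)$, $\phi_1=(1+\theta)\zeta^\flat$ and $\phi_2=\zeta^\flat-\eta$. Theorem \ref{thm.van} (2) applies to $\cT^\flat=\cT(\phi_1,\phi_2)$ and $L$. Since $\phi_2\leq-\eta$, Lemmas \ref{lem.tau} and \ref{lem.traces} give classes $\xi^\flat$ in $H^n(X_C,\cT^\flat\otimes L)$ whose local traces satisfy
\[
\max(\log|s_a^\flat|,-\eta)\geq(1+\theta)\zeta-\ep/2 .
\]

Let $e=\zeta^\flat-\zeta$. The effective divisors $D_e$ and $D_{\phi_1-\phi_2}$ are disjoint, so the natural map $\cT(\phi_1-Re,\phi_2-Re)\to\cT^\flat$ is an isomorphism for every $R\geq0$. For large $R$ we have
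\[
\phi_1-Re\leq\Phi,\qquad\phi_2-Re\leq\Phi-\eta\leq\Phi_\eta-\eta .
\]
Indeed, $\zeta\leq\Phi$ where $\zeta>-\sigma$, and $e=\sigma/2$ elsewhere. We obtain maps
\[
\cT^\flat\longrightarrow\cT(\Phi,\Phi_\eta-\eta)\longrightarrow\cO^+/\pi^\eta
\]
whose composite is the natural one. The middle term is the quotient of $\cT(\Phi,\Phi_N-N)$ by $\cT(\Phi_\eta-\eta,\Phi_N-N)$. The two functions defining this subsheaf differ by $(N-\eta)(1+\psi/Y)$. So \eqref{eq.hyp} and Theorem \ref{thm.van} (1) show that, for any $\ep'>0$, the image of $\pi^{\ep'}\xi^\flat$ lifts to $H^n(X_C,\cT(\Phi,\Phi_N-N)\otimes L)$.

Let $s_a$ be the local traces of these lifts. They are congruent modulo $\pi^\eta$ to $\pi^{\ep''}s_a^\flat$, with $\ep''$ arbitrarily small, because the corresponding classes agree in $H^n(U_{a,C},\cO^+/\pi^\eta)$. This proves (1).

(2) For each integer $0\leq i\leq I$, apply Theorem \ref{thm.van} (2) and Lemma \ref{lem.traces} to the sheaf $\cT(\Phi_i,\Phi_{i+1}-1)$ and the bundle $L+(n+1)A$, with $\ep=1/16$. Let $s_a^{(i)}$ be the resulting tuples. Put
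\[
\bar\tau=\max\Bigl(-\tfrac I2,\ \max_{i\leq I}\bigl(\tau(\Phi_i)-\tfrac i2\bigr)\Bigr),\qquad
t_a=\max\Bigl(-\tfrac I2,\ \max_{i\leq I}\log|\pi^{i/2}s_a^{(i)}|\Bigr).
\]
We have $\tau(\Phi_{i+1})-1-i/2\leq\bar\tau-1/2$ for all $i\leq I$; for $i=I$ this uses $\tau(\Phi_{I+1})\leq0$. Lemma \ref{lem.traces} then gives $\bar\tau-1/8\leq t_a\leq\bar\tau\leq0$. It also shows that the gluing errors of the tuples $\pi^{i/2}s_a^{(i)}$ are at most $t_a-3/8$. By Lemma \ref{lem.sections} the $t_a$ glue to a model function $t$, and (a) follows from that lemma and Lemma \ref{lem.tau}.

Take $s_a$ as in (1), with $\ep=\theta\eta/8$. Since $\tau(\Phi_N)-N\leq\bar\tau-N/2\leq t-N/3$, Lemma \ref{lem.sections} shows that $u_0=\max(\log|s_a|,t-N/3)$ is a model function satisfying (b). Moreover $u_0\geq(1+\theta)\zeta-\theta\eta/8$ on $\{\zeta\geq-\eta/4\}$. Therefore, for large $R$, the function
\[
\zeta'=(1+2\theta)\zeta-R\max(-\eta/8-\zeta,0)
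\]
is at most $u_0$ on $\{\zeta\leq-\eta/8\}$. On the complement of that set $K+L+dd^c\zeta'$ is nef, because $K+A$ is ample. By Lemma \ref{lem.max}, $u=\max(u_0,\zeta')$ satisfies (b) and (c).
\end{proof}

\section{Orthogonality for truncated metrics}

\subsection{Morse inequalities}
Fix $M\in\NS$ and a nef class $\Theta=M+c_0A$ with $c_0\geq0$. The \emph{energy} of a $\Theta$-psh function is
\[
\cE(\phi)=\sum_{i=0}^n\int\phi\,\Theta_\phi^i\Theta^{n-i}.
\]
It is nonpositive when $\phi\leq0$. If $\phi'\geq\phi$ are $\Theta$-psh, Lemma \ref{lem.stokes} gives
\begin{equation}\label{eq.energy}
\cE(\phi')-\cE(\phi)=\sum_{i=0}^n\int(\phi'-\phi)\,\Theta_{\phi'}^i\Theta_\phi^{n-i}\geq\int(\phi'-\phi)\,\Theta_{\phi'}^n .
\end{equation}
The next proposition is proved in \S\ref{app}.

\begin{prop}\label{prop.count}
Let $H\in\NS$ be nef and let $c>0$. There is a constant $B$ with the following property. Let $\phi\leq0$ be $\Theta$-psh, let $f$ be $c$-bounded with $0\leq f\leq1$, and assume that $M_\phi$ is nef on $\{f>0\}$. Fix $h\in(0,1]$. Call a model function $\phi'$ a \emph{competitor} if $\phi\leq\phi'\leq\phi+hf$ and $(M-H)_{\phi'}$ is nef on $\{\phi'>\phi\}$. Suppose that $\ep,v\geq0$ are real numbers such that
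\begin{enumerate}
\item $\cE(\phi')\leq\cE(\phi)+\ep$ for every competitor with $\phi'(g)\leq0$;
\item $(M-H)_{\phi'}^n(g)\leq v$ for every competitor with $\phi'(g)>0$.
\end{enumerate}
Then
\[
\int f\,(M_\phi^n-nM_\phi^{n-1}H)\leq v+B(h+\ep/h).
\]
\end{prop}

Note that competitors are $\Theta$-psh by Lemma \ref{lem.max}, so that $\phi'\leq\phi'(g)$.

\begin{lemma}\label{lem.conc}
There is a constant $B$ such that, for $Y\geq1$, $0<y\leq Y/2$ and $\phi\in\cP_Y(M)$,
\[
M_\phi^n(\{\phi>-y\})\leq V_Y(M)+By/Y.
\]
\end{lemma}

\begin{proof}
Put $\theta=y/Y$. As $\cP_Y(M)$ is stable under $\max$, it contains a function $\phi^+\geq\phi$ whose energy is within $\theta^2$ of the supremum. Apply Proposition \ref{prop.count} to $\phi^+$, with $H=0$, $h=\theta$ and $f=1+\phi^+/Y$. A competitor with $\phi'(g)\leq0$ belongs to $\cP_Y(M)$. For any other competitor, $\max(\phi'-\phi'(g),-Y)$ does. So
\[
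\int f\,M_{\phi^+}^n\leq V_Y(M)+O(\theta).
\]

Put $v=(1-\theta)\phi^+-y$, $u=\max(\phi,v)$ and $M'=M+\theta c_0A$. Then $-Y\leq v\leq-y$ and $0\leq u-v\leq y$. The class $M'_v=(1-\theta)M_{\phi^+}+\theta\Theta$ is nef on $\{f>0\}$, and so is $M'_u$ by Lemma \ref{lem.max}. On $\{\phi>-y\}$ we have $f\geq1-\theta$ and $M'_u=M_\phi+\theta c_0A$. Using \eqref{eq.cutoff}, we conclude that
\[
(1-\theta)M_\phi^n(\{\phi>-y\})\leq\int f\,(M'_u)^n\leq\int f\,(M'_v)^n+O(\theta)\leq V_Y(M)+O(\theta).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem.morse}
Let $M\in\cC$ and let $H\in\NS$ be nef. There is a constant $B$ with the following property. For all $d,Y\geq1$ and $\ep>0$ there is $\phi_0\in\cP_Y(M)$ such that
\[
\int\max(1+\psi/y,0)\,(M_\phi^n-nM_\phi^{n-1}H)\leq V_d(M-H)+\ep+Bd/y
\]
whenever $1\leq y\leq Y$ and $\phi,\psi\in\cP_Y(M)$ satisfy $\phi\geq\max(\phi_0,\psi)$.
\end{lemma}

\begin{proof}
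Call $(\phi,\tilde\phi)$ \emph{admissible} if $\phi\in\cP_Y(M)$, if $\phi-d\leq\tilde\phi\leq\phi$, and if $(M-H)_{\tilde\phi}$ is nef on $\{\tilde\phi>\phi-d\}$. For example, $(\phi,\phi-d)$ is admissible. By Lemma \ref{lem.max}, $\tilde\phi$ is $\Theta$-psh and $M_{\tilde\phi}$ is nef on $\{\phi>-Y\}$.

Take $h$ small, and choose an admissible $(\phi_0,\tilde\phi_0)$ such that $\cE(\tilde\phi_0)$ is within $h^2$ of the supremum. For $\phi\geq\phi_0$, put $\tilde\phi=\max(\tilde\phi_0,\phi-d)$. The pair $(\phi,\tilde\phi)$ is admissible, and its energy $\cE(\tilde\phi)$ is again within $h^2$ of the supremum.

Apply Proposition \ref{prop.count} to $\tilde\phi$ and $f=\max(1+\psi/y,0)$. For a competitor $\phi'$, the class $(M-H)_{\phi'}$ is nef on $\{\phi'>\phi-d\}$ by Lemma \ref{lem.max}. If $\phi'(g)\leq0$, then $(\max(\phi,\phi'),\phi')$ is admissible. If $\phi'(g)>0$, then $\max(\phi'-\phi'(g),-d)\in\cP_d(M-H)$, because $\phi\leq0$. Hence
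\[
\int f\,(M_{\tilde\phi}^n-nM_{\tilde\phi}^{n-1}H)\leq V_d(M-H)+O(h).
\]
By \eqref{eq.cutoff}, replacing $\tilde\phi$ with $\phi$ changes the left-hand side by $O(d/y)$.
\end{proof}

\subsection{The curve class of an extremal sequence}\label{ss.gamma}
Let $M\in\cC^\circ$, and fix $\delta>0$ with $M-\delta A\in\cC$. For each integer $j\geq1$ choose $\psi_j\in\cP_j(M-\delta A)$. By Lemma \ref{lem.basic} (2), we can choose $\phi_j\in\cP_j(M)$ so that, with $P_j=M_{\phi_j}$:
\begin{itemize}
\item $\phi_j\geq\psi_j$ and $P_j^n(g)\geq V_j(M)-1/j$;
\item $\phi_j$ dominates the functions $\phi_0$ of Lemma \ref{lem.morse} for $Y=j$, $\ep=1/j$, $H=A/i$ and all integers $1\leq i,d\leq j$.
\end{itemize}
Put $\chi_{j,y}=\max(1+\psi_j/y,0)$. By Lemma \ref{lem.conc}, for every fixed $y$,
\begin{equation}\label{eq.dirac}
P_j^n(g)\longrightarrow V(M),\qquad P_j^n\bigl(\{\psi_j>-y\}\setminus\{g\}\bigr)\longrightarrow0 .
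\end{equation}
After passing to a subsequence, the limits
\[
\gamma_y(H)=\lim_j\int\chi_{j,y}\,HP_j^{n-1}
\]
exist for all $H\in\NS$ and all integers $y\geq1$. For $H$ nef they are nonnegative, increase with $y$, and are bounded by $H\Theta^{n-1}$. So $\gamma=\lim_y\gamma_y$ is a linear form on $\NS$.

\begin{thm}\label{thm.orth}
One has $\gamma(M)=V(M)$. Moreover, for all integers $i,d\geq1$,
\begin{equation}\label{eq.sub}
V_d(M-A/i)\geq V(M)-n\gamma(A)/i .
\end{equation}
\end{thm}

\begin{proof}
Letting $j\to\infty$ and then $y\to\infty$ in Lemma \ref{lem.morse} gives \eqref{eq.sub}. For $H$ nef, apply Lemma \ref{lem.conc} to $\phi_j\in\cP_j(M+H)$. The same passage to the limit gives
\[
V(M+H)\geq V(M)+n\gamma(H).
\]
Since $V^{1/n}$ is concave and homogeneous, there is a linear form $\ell$ on $\NS$ with $\ell(M)=nV(M)$ and $V(M+H)\leq V(M)+\ell(H)+O(\|H\|^2)$ for small $H$. Comparing, we find that $\ell-n\gamma$ is nonnegative on nef classes and nonpositive on the ample class $A$. So $\ell=n\gamma$.
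\end{proof}

\begin{cor}\label{cor.boundary}
Let $w_{j,y}$ be model functions with $B\psi_j\leq w_{j,y}\leq-B\phi_j$ for a constant $B$. Then
\[
\limsup_y\ \limsup_j\int\chi_{j,y}\,dd^cw_{j,y}\,P_j^{n-1}\leq0.
\]
\end{cor}

\begin{proof}
We drop the index $j$ and assume $j>2y$. Put $\mu=AP^{n-1}$ and $\omega=dd^c\chi_y\,P^{n-1}$. The measure $\omega$ is carried by $S=\{\psi\geq-y\}$. Choose $c$ with $cA-\Theta$ nef. Then $\omega+(c/y)\mu|_S\geq0$. Lemma \ref{lem.stokes} and the inequalities $\psi\leq\phi\leq0$ give
\[
\int\chi_y\,dd^cw\,P^{n-1}=\int w\,\omega\leq B\int(-\phi)\,\omega+\frac{2Bc}y\int_S|\psi|\,\mu .
\]
The first integral on the right equals $\int\chi_y(M-P)P^{n-1}$. Its iterated limit is $\gamma(M)-V(M)=0$. The second term is at most $4Bc\int(\chi_{2y}-\chi_y)\mu$, whose iterated limit is also $0$.
\end{proof}

\section{Comparison of the canonical volumes}

From now on $X_0$ is of general type, and $v_0=\vol(K_{X_0})>0$.

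\begin{prop}\label{prop.key}
In the situation of \S\ref{ss.gamma}, one has $\gamma(K)\geq v_0^{1/n}\,V(M)^{1-1/n}$.
\end{prop}

\begin{proof}
Put $c=(n+3)/\delta$. Fix an integer $N\geq6c$ and a number $\ep\in(0,1)$. Fix a large integer $D\geq c$ with $DM\in\ZZ K+p^N\ZZ A$, so that $DM$ is the class of a line bundle $L$ on $\cX/\pi^N$. Given $y$, put $I=2Dy+N+4$. We take $j$ large, set $Y=j$, and drop the index $j$. Let
\[
\Phi=(D-\ep)\phi+\ep\psi .
\]
Then $L+dd^c\Phi_i=(D-\ep)P+(\ep-i/Y)M_\psi+(i/Y)M$. So \eqref{eq.hyp} holds once $j$ is large.

We first look at the Gauss point. The number $x=AP^{n-1}(g)$ is bounded, and $P^n(g)$ is bounded away from $0$. By Lemma \ref{lem.germ} and the second inequality of \eqref{eq.KT}, there is $\zeta$ as in Proposition \ref{prop.lift} such that the nef class $Q=(L-(n+2)A)_\zeta|_g$ satisfies
\[
Q^n\geq(D-\ep)^nP^n(g)-n(n+2)(D-\ep)^{n-1}x-1/D .
\]
The first inequality of \eqref{eq.KT} now gives
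\[
Q\cdot(P|_g)^{n-1}\geq(D-\ep)P^n(g)-(n+2)x-O(1/D),
\]
where the implied constant depends only on $M$. Thus $L_\zeta P^{n-1}(g)\geq(D-\ep)P^n(g)-O(1/D)$.

Let $t,u$ be given by Proposition \ref{prop.lift} (2), with $\theta$ very small. Put
\[
\psi'=D\phi+c(\psi-\phi),\qquad w=\max(u,\psi'),\qquad T=K+L+dd^cw .
\]
Since $w\geq u$ with equality at $g$, property (c) yields
\begin{equation}\label{eq.atg}
TP^{n-1}(g)\geq KP^{n-1}(g)+(D-\ep)P^n(g)-O(1/D).
\end{equation}

Next we bound the negativity of $T$ on $\Omega=\{\psi>-y\}$. On this set $t\geq-Dy-1>-I/2$, and $K+L+dd^c\psi'=K+(D-c)P+cM_\psi$ is nef. By (a), (b) and Lemma \ref{lem.max}, the class $T+(n+1)A$ is nef on $\Omega$, and $T$ is nef on $\Omega\setminus\Sigma$, where
\[
\Sigma=\{\psi'\leq t-N/3\}.
\]
Put $\mu=AP^{n-1}$. It follows that
\begin{equation}\label{eq.bulk}
\int\chi_y\,TP^{n-1}\geq TP^{n-1}(g)-(n+1)\int_\Sigma\chi_y\,\mu .
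\end{equation}

To estimate the last integral, consider $f=t-D\phi+c(\psi-\phi)$ and $f^+=\max(f,0)$. By (a) and the choice of $c$, the class
\[
dd^cf-A+(D+c)P=\bigl(K+L+(n+1)A+dd^ct\bigr)+\bigl(cM_\psi-(n+2)A-K\bigr)
\]
is nef on $\Omega$. On the components where $f\leq0$, the class $dd^cf^+$ is effective. As $f(g)\leq0$, we obtain
\[
\int_{\{f>0\}}\chi_y\,\mu\leq\int\chi_y\,dd^cf^+\,P^{n-1}+(D+c)\,P^n(\Omega\setminus\{g\}).
\]
We have $0\leq f^+\leq-D\phi$. So Corollary \ref{cor.boundary} and \eqref{eq.dirac} show that the left-hand side tends to $0$ as $j\to\infty$ and then $y\to\infty$.

On $\Sigma\cap\{f\leq0\}$ we have $N/3\leq t-\psi'=f+2c(\phi-\psi)\leq-2c\psi$. Thus $\chi_{y_0}$ vanishes there, where $y_0=\lfloor N/6c\rfloor$. Consequently
\begin{equation}\label{eq.bad}
\limsup_y\ \limsup_j\int_\Sigma\chi_y\,\mu\leq\gamma(A)-\gamma_{y_0}(A).
\end{equation}

Finally, write
\[
\int\chi_y\,KP^{n-1}=\int\chi_y\,TP^{n-1}-D\int\chi_y\,P^n-\int\chi_y\,dd^c(w-D\phi)\,P^{n-1}.
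\]
Corollary \ref{cor.boundary} applies to the last term, since $c\psi\leq w-D\phi\leq-D\phi$. By \eqref{eq.KT}, $KP^{n-1}(g)\geq v_0^{1/n}P^n(g)^{1-1/n}$. Combining this with \eqref{eq.dirac} and \eqref{eq.atg}--\eqref{eq.bad}, we get
\[
\gamma(K)\geq v_0^{1/n}V(M)^{1-1/n}-\ep V(M)-O(1/D)-(n+1)\bigl(\gamma(A)-\gamma_{y_0}(A)\bigr).
\]
Now let $D\to\infty$, $\ep\to0$ and $N\to\infty$.
\end{proof}

\begin{cor}\label{cor.K}
The class $K$ belongs to $\cC^\circ$, and $V(K)\geq v_0$.
\end{cor}

\begin{proof}
Let $s_0=\inf\{s:K+sA\in\cC\}$, so that $s_0<1$. Let $M=K+sA$ with $0\leq s\leq1$ and $s>s_0$. Then $M\in\cC^\circ$, and Theorem \ref{thm.orth} and Proposition \ref{prop.key} give
\[
V(M)=\gamma(K)+s\gamma(A)\geq v_0^{1/n}V(M)^{1-1/n}.
\]
Hence $V(M)\geq v_0$. Choose an integer $i$ with $iv_0>nA(K+2A)^{n-1}$; it does not depend on $s$. By \eqref{eq.sub}, $V_d(M-A/i)>0$ for all $d$, so $M-A/i\in\cC$. If $s_0\geq0$, this contradicts the definition of $s_0$ when $s$ is close to $s_0$. Therefore $s_0<0$, and we may take $s=0$.
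\end{proof}

\begin{thm}\label{thm.main}
Let $\cX$ be a proper smooth formal scheme over $\cO_k$ whose special fiber is a geometrically connected projective variety of general type. Then $\vol(K_X)=\vol(K_{X_0})$.
\end{thm}

\begin{proof}
Semicontinuity gives $\vol(K_X)\leq v_0$. For the converse, fix $\delta>0$ with $K-\delta A\in\cC^\circ$, and an integer $m$ with $(m-1)\delta>n+2$. Let $\Lambda_N$ be the image of $H^0(\cX/\pi^N,mK)$ in $H^0(X_0,mK)$. We claim that for every $N$,
\begin{equation}\label{eq.claim}
[\Lambda_N]\geq(m-1)^n\,V(K-\delta A).
\end{equation}

Take $Y$ large and $\psi\in\cP_Y(K-\delta A)$. Put $L=(m-1)K$, $\Phi=(m-1)\psi$ and $I=N$. Then \eqref{eq.hyp} holds. By Lemma \ref{lem.germ}, we can choose $\psi$ and $\zeta$ such that $Q=(L-(n+2)A)_\zeta|_g$ has $Q^n$ at least the right-hand side of \eqref{eq.claim}, up to an arbitrarily small error.

Since $\tau(\Phi_N)\leq0$, the tuples $s_a$ of Proposition \ref{prop.lift} (1) glue to elements of $H^0(\cX/\pi^N,mK)\otimes\cO_C$. Writing $|\Lambda_N|$ for the norm of local lifts of a basis, and letting $\ep\to0$, we get
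\[
\max(\log|\Lambda_N|,-\eta)\geq(1+\theta)\zeta .
\]
Both sides vanish at $g$. Restricting to the strict transform of $X_0$ and letting $\theta\to0$, we see that the moving part of $\Lambda_N$ exceeds $K+(n+2)A+Q$ by a pseudoeffective class. So $[\Lambda_N]\geq Q^n$, which proves \eqref{eq.claim}.

The modules $H^0(\cX/\pi^N,mK)$ have finite length. By the Mittag-Leffler condition, $\Lambda_N$ is the image $\Lambda$ of $H^0(\cX,mK)$ for large $N$. Let $\cY\to\cX$ be the blow-up of the base ideal of $H^0(\cX,mK)$, and let $G$ be the moving part of $mK$ on $\cY$. The formal scheme $\cY$ is flat over $\cO_k$, and $G$ is globally generated. The strict transform of $X_0$ is a component of $\cY_0$, so $G^n\cdot\cY_0\geq[\Lambda]$. Higher cohomology of a nef bundle grows like $O(r^{n-1})$, whence
\[
h^0(X,rmK)\geq\operatorname{rank}H^0(\cY,rG)\geq(h^0-h^1)(\cY_0,rG)\geq\frac{[\Lambda]}{n!}\,r^n-O(r^{n-1}).
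\]
Thus $\vol(K_X)\geq(1-1/m)^nV(K-\delta A)$. Let $m\to\infty$ and then $\delta\to0$, and apply Corollary \ref{cor.K}.
\end{proof}

\begin{cor}\label{cor.alg}
Under the same hypotheses, $\cX$ is the completion of a proper smooth algebraic space over $\cO_k$, whose generic fiber is of general type.
\end{cor}

\begin{proof}
Here $\kappa$ is arbitrary. By Theorem \ref{thm.main}, $X$ carries $n$ algebraically independent meromorphic functions. A proper rigid space with this property is the analytification of a proper algebraic space \cite{Con}. Choose a flat proper model of that algebraic space over $\cO_k$ \cite{CLO}. After an admissible blow-up, its completion has a proper map to $\cX$ which is an isomorphism on generic fibers. This map is a formal modification. By Artin's theorem on contractions \cite[Theorem 3.1]{Art}, it is induced by a modification of algebraic spaces, and the target algebraizes $\cX$.
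\end{proof}

\section{Appendix: counting sections on vertical divisors}\label{app}

This appendix proves Proposition \ref{prop.count}. We start with a consequence of the theory of Newton--Okounkov bodies \cite{KK}.

\begin{lemma}\label{lem.okounkov}
Let $E$ be a polarized projective variety of dimension $n$. If $\Lambda$ is a linear system on $E$ whose moving part has degree at most $r$, with $r\geq1$, then $\dim\Lambda\leq[\Lambda]/n!+O(r^{n-1})$. The implied constant depends only on $E$ and the polarization.
\end{lemma}

\begin{proof}
View $\Lambda$ as a space of rational functions containing $1$. Let $\nu$ be the $\ZZ^n$-valued valuation given by the graded lexicographic order at a smooth point of $E$. The set $S=\nu(\Lambda\setminus0)$ has $\dim\Lambda$ elements. It lies in a cube of side $O(r)$, because multiplicities are bounded by degrees. So $\dim\Lambda\leq\vol(\operatorname{conv}S)+O(r^{n-1})$.

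Suppose this volume is positive. Then the field $F$ generated by $\Lambda$ has finite index in $\kappa(E)$. The Newton--Okounkov body $\Delta$ of $\bigoplus_a\Lambda^a$ contains $S$. Computing the growth of $\dim\Lambda^a$ in two ways gives
\[
\frac{\vol(\Delta)}{[\ZZ^n:\nu(F^\times)]}=\frac{[\Lambda]}{n!\,[\kappa(E):F]} .
\]
As $[\ZZ^n:\nu(F^\times)]\leq[\kappa(E):F]$, we get $\vol(\operatorname{conv}S)\leq[\Lambda]/n!$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.count}]
We first reduce to a region where $A$ is a vertical divisor. Put $\rho_i=\max(1+\log|\lambda_i|,0)$, using any local lift of $\lambda_i$. By Lemma \ref{lem.sections}, $A+dd^c\rho_i$ is trivial on $\{\rho_i>0\}$, and $\rho_i$ is $A$-psh. Put $\rho_{\leq i}=\max_{i'\leq i}\rho_{i'}$ and $\rho_{\leq-1}=0$. Since $\rho_{\leq n}=1$, the functions
\[
f_i=\min(f,\rho_{\leq i})-\min(f,\rho_{\leq i-1})
\]
sum to $f$. They satisfy $0\leq f_i\leq\min(f,\rho_i)$, and they are $c'$-bounded with $c'$ depending only on $c$ and $n$. So it suffices to treat the case $f\leq\rho_i$, provided we prove the inequality with $f(g)v$ in place of $v$.

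Write $M-H=aK+bA$. Fix a model $\cW$ over $\cO_{k'}$ on which all these functions are defined, and put $e=[k':k]$. The $\QQ$-line bundle
\[
\cL=aK+D_{\phi-b\rho_i}
\]
exists on $\cW$, and its class on the support of $D_f$ is $(M-H)_\phi$. For $r$ large and sufficiently divisible, we estimate in two ways the length of the $\cO_{k'}$-module
\[
\Gamma=H^0\bigl(\cW,\ \cO(r\cL+rhD_f)/\cO(r\cL)\bigr).
\]

\emph{Lower bound.} Fix $m$ such that $Z=mhD_f$ is Cartier. The sheaf above has a filtration with $r/m$ graded pieces, which are line bundles on $Z$. Write $f=f'-f''$ with $f',f''$ $cA$-psh, and put $\xi'=cA+dd^cf'$ and $\xi''=cA+dd^cf''$. The graded pieces have classes $r(\alpha_t-\beta)$ with $0\leq t\leq1$, where
\[
\alpha_t=M_\phi+h\bigl(t\xi'+(1-t)\xi''\bigr),\qquad\beta=H+h\xi''
\]
are nef on $Z$. Each piece satisfies
\begin{equation}\label{eq.siu}
h^0-h^1\geq\frac{r^n}{n!}\bigl((\alpha_t^n-n\alpha_t^{n-1}\beta)\cdot Z\bigr)-o(r^n),
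\end{equation}
uniformly in $t$.

Let us recall the proof of \eqref{eq.siu}. Since $h^0-h^1$ is superadditive in short exact sequences, we may replace $\cO_Z$ by a coherent sheaf $\mathcal G$ on $Z_{\rm red}$. Add the same small ample class to $\alpha_t$ and $\beta$, and let $B_0$ be a general very ample divisor in the class $m'\beta$. For a line bundle $G$ of class $r\alpha_t$ and $s=r/m'$, restriction to $sB_0$ gives
\[
(h^0-h^1)(\mathcal G\otimes G(-sB_0))\geq(h^0-h^1)(\mathcal G\otimes G)-s\,h^0(\mathcal G\otimes G|_{B_0}).
\]
By Fujita vanishing and Riemann--Roch, this yields \eqref{eq.siu}.

On $Z$, the class $M_\phi$ is nef and is dominated by the nef class $\Theta_\phi$. So the terms involving $h$ are bounded by total masses. Summing over the graded pieces, we find
\begin{equation}\label{eq.lower}
\operatorname{length}\Gamma\geq\frac{e\,r^{n+1}}{n!}\Bigl(h\int f\,(M_\phi^n-nM_\phi^{n-1}H)-Bh^2-o(1)\Bigr),
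\end{equation}
with $B$ depending only on $c$, $\Theta$ and $H$.

\emph{Upper bound.} Choose Weil divisors $0=G_0\leq G_1\leq\dots\leq G_l=rhD_f$ such that each $G_j-G_{j-1}$ is a component $E_j$. Add all the copies of the strict transform of $X_0$ last; there are $erhf(g)$ of them, and $l=O(r)$. Put
\[
\Gamma_j=H^0\bigl(\cO(r\cL+G_j)/\cO(r\cL)\bigr),\qquad\Lambda_j=\Gamma_j/\Gamma_{j-1}.
\]
Then $\Lambda_j$ is a space of sections of a torsion-free sheaf of rank one on $E_j$.

Let $\fa_j$ be the fractional ideal generated by $1$ and by the local lifts of elements of $\Gamma_j$, written in local generators of $r\cL$. Put $\phi^{(j)}=\phi+\frac1r\log|\fa_j|$. By Lemma \ref{lem.sections}, the $\phi^{(j)}$ form an increasing sequence of competitors. If $\Lambda_j\neq0$, the restriction of $r(M-H)_{\phi^{(j)}}$ to the strict transform of $E_j$ is the moving part of $\Lambda_j$. In that case
\begin{equation}\label{eq.step}
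(M-H)^n_{\phi^{(j)}}(E_j)=\frac{b_{E_j}[\Lambda_j]}{r^n},\qquad(\phi^{(j)}-\phi^{(j-1)})(E_j)\geq\frac1{e\,r\,b_{E_j}} .
\end{equation}
This moving part is dominated by the nef class $r\Theta_{\phi^{(j)}}$. Its degree with respect to a fixed ample class $c''A+dd^c\rho$ on $\cW_0$ is therefore $O(r)$, uniformly in $j$. By Lemma \ref{lem.okounkov},
\[
\operatorname{length}\Gamma\leq\frac1{n!}\sum_j[\Lambda_j]+O(r^n).
\]

Let $j_0$ be the last index with $\phi^{(j_0)}(g)\leq0$. By \eqref{eq.energy}, \eqref{eq.step} and hypothesis (1),
\[
\sum_{j\leq j_0}[\Lambda_j]\leq e\,r^{n+1}\bigl(\cE(\phi^{(j_0)})-\cE(\phi)\bigr)\leq e\,r^{n+1}\ep .
\]
For $j>j_0$ we have $\phi^{(j)}(g)>\phi(g)$, so $E_j$ is the strict transform of $X_0$. Hypothesis (2) and \eqref{eq.step} then give $[\Lambda_j]\leq r^nv$. Hence
\[
\operatorname{length}\Gamma\leq\frac{e\,r^{n+1}}{n!}\bigl(\ep+hf(g)v+o(1)\bigr).
\]
Comparing with \eqref{eq.lower} and letting $r\to\infty$ finishes the proof.
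\end{proof}

\end{document}
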